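\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega^{\rm spin}_3}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[2]{\medskip\noindent$\bullet$ {\bf Step #1}\quad #2\par\smallskip}

\begin{document}

\title[The Torelli group and homology cobordism]{The lower central series of the Torelli group and homology cobordism of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two 3-manifolds are $Y_n$-equivalent if they differ by a twist along a surface by an element of the $n$-th term of the lower central series of the Torelli group. For every $n\ge2$ we classify all compact oriented 3-manifolds up to $Y_n$-equivalence and homology cobordism. For closed manifolds and $n=2k-2$, the complete invariant consists of the nilpotent quotient $G/G_k$ of the fundamental group, the spin bordism class of the manifold over $G/G_k$, and the Rochlin invariant. For $n=2k-3$ the bordism class is taken modulo an explicit subgroup generated by 3-tori. It follows that these data determine every finite type invariant of homology cobordism, with any coefficients. The theorem extends Massuyeau's classification in degree $2$ to all degrees.
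\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Garoufalidis and Levine \cite{GL1} studied the Torelli group by letting it act on 3-manifolds. They twisted Heegaard splittings of homology spheres by elements of its lower central series, and showed that finite type invariants record the result as a trivalent graph. Goussarov \cite{Go} and Habiro \cite{Ha} developed the corresponding equivalence relations for arbitrary 3-manifolds. The basic problem of the theory is to find out what a twist by the $n$-th term of the lower central series preserves.

Garoufalidis and Levine later took up this problem modulo homology cobordism \cite{GL2,Le}. Graphs with a loop then have no effect, and trees are related to the nilpotent quotients of the fundamental group. In this form the problem has been studied mostly for homology cylinders, whose nilpotent quotients are free. There Conant, Schneiderman and Teichner \cite{CST2} solved it up to an undetermined 2-torsion group in every fourth degree. For general closed manifolds the answer is known for $n=1$, by Matveev \cite{Mt}, and for $n=2$, by Massuyeau \cite{Ma1}. We know of no answer in any higher degree; see the surveys \cite{HM,Ma3}.

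In this paper we solve the problem modulo homology cobordism, in every degree and for every compact oriented 3-manifold.

\subsection{The Torelli group and homology cobordism}

Manifolds are smooth, compact and oriented. The letters $M,M'$ stand for connected 3-manifolds with identified boundaries, possibly empty. Diffeomorphisms and cobordisms are relative to the boundary. A \emph{homology cobordism} is a cobordism in which both ends include by isomorphisms on integral homology.

Take a connected surface with one boundary component inside $M$, cut along it, and reglue by an element of the $n$-th lower central subgroup of its Torelli group. This operation generates the relation of \emph{$Y_n$-equivalence}. By a theorem of Habiro \cite{Ha,HM}, the same relation is generated by surgery on tree claspers with $n$ nodes, and we use this second description throughout.

We call $M$ and $M'$ \emph{$Y_n$-cobordant}, and write $M\approx_nM'$, if they are connected by a finite sequence of $Y_n$-equivalences and homology cobordisms.

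\subsection{The role of spin bordism}

The lower central series of a group $G$ is $G_1=G$, $G_{k+1}=[G,G_k]$. The Rochlin invariant $R\in\Z/16$ of a closed spin 3-manifold is the signature of a spin 4-manifold that it bounds.

Put $G=\pi_1M$ and $N=G/G_k$, where $k\ge 2$. Fix a spin structure $s$ on $M$ and a map $f:M\to BN$ inducing the quotient map.

\begin{definition}\label{def.comp}
A \emph{comparison of level $k$} from $(M,s)$ to $M'$ is an extension of $s$ and $f$ to the closed manifold $M'\cup_\partial -M$, such that the map on $M'$ induces an isomorphism $\pi_1M'/(\pi_1M')_k\to N$. Its invariants are
$$\delta=[M'\cup_\partial -M]\in\Om(BN),\qquad \rho=R(M'\cup_\partial-M)\in\Z/16 .$$
\end{definition}

We write $\Om(N)$ for $\Om(BN)$. If the manifolds are closed, a comparison is just a spin structure $s'$ on $M'$ and an isomorphism of the nilpotent quotients. Then $\delta=[M',s']-[M,s]$ and $\rho=R(M',s')-R(M,s)$.

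Three commuting elements $u,v,w\in N$, together with a spin structure on $T^3$, define a class $t(u,v,w)\in\Om(N)$.

\begin{definition}\label{def.S}
For $k\ge3$ let $\cS_k(N)\subseteq\Om(N)$ be the subgroup generated by the classes $t(u,v,w)$ with
$$u\in N_p,\quad v\in N_q,\quad w\in N_r,\qquad p+q+r=2k-1,\qquad 1\le p,q,r\le k-1 .$$
The spin structure must be the bounding one on each circle factor whose \emph{weight} $p$, $q$ or $r$ is at least $2$.
\end{definition}

Any two of the weights add up to at least $k$, so $u,v,w$ do commute.

A framed link $L\subset M$ is \emph{hyperbolic} if its components $a_1,b_1,\dots,a_d,b_d$ are null-homologous and its linking matrix, with the framings on the diagonal, is a sum of blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. It has \emph{depth $k$} if every component lies in $G_k$. The result of surgery on $L$ is denoted by $M_L$.

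\subsection{Statement of the results}

In both theorems $s$ is an arbitrary spin structure on $M$.

\begin{theorem}\label{thm.even}
For $k\ge2$ the following are equivalent:
\begin{itemize}
\item[(i)] $M$ and $M'$ are $Y_{2k-2}$-cobordant.
\item[(ii)] There is a comparison of level $k$ from $(M,s)$ to $M'$ with $\delta=0$ and $\rho=0$.
\item[(iii)] $M'=M_L$ for a hyperbolic link $L\subset M$ of depth $k$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm.odd}
For $k\ge3$, the manifolds $M$ and $M'$ are $Y_{2k-3}$-cobordant if and only if there is a comparison of level $k$ from $(M,s)$ to $M'$ with $\delta\in\cS_k(N)$ and $\rho=0$.
\end{theorem}

The first consequence concerns finite type invariants in the sense of Goussarov and Habiro.

\begin{corollary}\label{cor.fti}
Let $v$ be a finite type invariant of closed 3-manifolds, of degree less than $2k-2$, with values in any abelian group. If $v$ is invariant under homology cobordism, then $v(M)$ is determined by the isomorphism class of the triple
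$$\bigl(\,G/G_k,\ \ [M,s]\in\Om(G/G_k),\ \ R(M,s)\,\bigr).$$
\end{corollary}

Next, the Kirby--Siebenmann invariant is the only difference between smooth and topological homology cobordism that the theory can see.

\begin{corollary}\label{cor.top}
If there is a topological homology cobordism from $M$ to $M'$ with zero Kirby--Siebenmann invariant, then $M\approx_nM'$ for all $n$.
\end{corollary}

In two opposite situations the answer becomes very simple.

\begin{corollary}\label{cor.stable}
If $G_k=G_{k+1}$ for some $k\ge2$, then $M\approx_{2k-2}M'$ implies $M\approx_nM'$ for all $n$. In particular, if $H_1(M)$ is cyclic, then $M\approx_2M'$ implies $M\approx_nM'$ for all $n$.
\end{corollary}

\begin{corollary}\label{cor.free}
A closed manifold $M$ is $Y_n$-cobordant to $\#^m S^1\times S^2$ for all $n$ if and only if $G$ has the same lower central quotients $G/G_k$ as the free group of rank $m$, and $R(M,s)=0$ for every spin structure $s$.
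\end{corollary}

\subsection{Plan of the proof}

Section~\ref{sec.pre} collects the algebra and the results that we quote. Section~\ref{sec.proofs} contains the proofs.

The main implication is (iii)$\Rightarrow$(i). It is false without homology cobordism. For instance, every homology sphere with zero Rochlin invariant is surgery on a hyperbolic link in $S^3$, and such a link has every depth. The argument has two parts.
\begin{itemize}
\item After a $Y_{2k-2}$-equivalence, a link of depth $k$ can be traded for one of depth $k+1$. This is a computation with 3-tori in bordism groups.
\item Surgery on a sufficiently deep link is a $Y_n$-cobordism. Here we make the equivariant intersection form standard by successive approximation, and then represent half of the homology by embedded gropes.
\end{itemize}
Section~\ref{sec.dis} compares the results with earlier work, and section~\ref{sec.end} poses a question.

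\section{Preliminaries}\label{sec.pre}

\subsection{Generalities on groups and forms}

Let $I\subset\Z G$ be the augmentation ideal, and let $*$ denote the conjugate transpose of matrices for the involution $g\mapsto g^{-1}$. Let $\Psi_0$ be a sum of blocks $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Put $J=\Psi_0+\Psi_0^*$, so that $J=J^*$ and $J^2=1$. The following is the usual Hensel lemma for quadratic forms; compare \cite{W2}.

\begin{lemma}\label{lem.hensel}
Let $\Psi$ be a matrix over $\Z G$ with $\Psi\equiv\Psi_0 \bmod I$. For every $n$ there are matrices $B$ and $C$ with $C\equiv1\bmod I$ and
$$C\Psi C^*\equiv\Psi_0+B-B^*\mod I^n .$$
\end{lemma}

\begin{proof}
We work modulo matrices of the form $B-B^*$. These are preserved by congruence, and modulo them any term may be replaced by its conjugate transpose. Suppose $\Psi=\Psi_0+Q$, where $Q$ has entries in $I^j$, and put $C=1-QJ$. Modulo $I^{2j}$,
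$$C\Psi C^*\equiv\Psi_0+Q-QJ\Psi_0-\Psi_0JQ^*\equiv\Psi_0+Q-QJ(\Psi_0+\Psi_0^*)=\Psi_0 .$$
Now iterate.
\end{proof}

Let $F$ be free of rank $m$, and let $\nu_i(m)$ be the rank of $F_i/F_{i+1}$. This is a polynomial in $m$ of degree $i$. Hopf's formula gives $H_2(F/F_k)=F_k/F_{k+1}$. Igusa and Orr \cite{IO} proved that
\begin{itemize}
\item $H_3(F/F_k)$ is free abelian of rank $\sum_{i=k}^{2k-2}\bigl(m\nu_i(m)-\nu_{i+1}(m)\bigr)$;
\item the map $H_3(F/F_{2k-1})\to H_3(F/F_k)$ is zero.
\end{itemize}
The Atiyah--Hirzebruch spectral sequence gives $\Om(N)$ a natural filtration whose layers are subquotients of $H_1(N;\Z/2)$, $H_2(N;\Z/2)$ and $H_3(N)$.

\begin{lemma}\label{lem.vanish}
Let $F$ be free on $2k$ generators, divided into three sets of sizes $p,q,r\le k$. Let $u\in F_p$, $v\in F_q$, $w\in F_r$ be iterated commutators, each involving every generator of its set once. Give $T^3$ a spin structure that bounds on each factor of weight at least $2$. Then $t(u,v,w)=0$ in $\Om(F/F_k)$.
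\end{lemma}

\begin{proof}
A class $\xi\in H^1(F/F_k;\Z/2)$ acts on $\Om(F/F_k)$ as an automorphism, by adding the pullback of $\xi$ to the spin structure. Using this action we may assume that the factors of weight $1$ bound as well.

Let $\epsilon_i$ be the endomorphism of $F/F_k$ that kills the $i$-th generator and fixes the others. It kills one of $u,v,w$. So $\epsilon_it(u,v,w)$ bounds $D^2\times T^2$, and $t(u,v,w)$ is fixed by the idempotent $e=\prod_i(1-\epsilon_i)$. It remains to show that $e=0$ on $\Om(F/F_k)$.

For $j=1,2,3$ the group $H_j(F/F_k)$ is free abelian, and its rank is a polynomial of degree less than $2k$ in the rank of $F$. The trace of $e$ on this group is the $2k$-th difference of that polynomial, which is zero. Hence $e=0$ on these groups, and also on $H_1$ and $H_2$ with coefficients in $\Z/2$. So $e$ vanishes on each layer of $\Om(F/F_k)$. An idempotent with this property is zero.
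\end{proof}

\subsection{A review of claspers and gropes}

A \emph{tree} is a tree clasper. If it has $n$ nodes, it has $n+2$ leaves, which are framed knots. A \emph{Y-graph} is a tree with one node. Surgery on a union $T$ of trees gives a manifold $M^T$. We use the following standard facts; see \cite{Ha,GGP,HM}, \cite{CT} for gropes, and \cite{Mt,Ma2} for (C5).

\begin{itemize}
\item[(C1)] Surgery on a tree replaces a handlebody $H$, its regular neighborhood, by a homology handlebody $H'$. The maps $H_1(\partial H)\to H_1(H)$ and $H_1(\partial H)\to H_1(H')$ have the same kernel. A $Y_{n+1}$-equivalence is a $Y_n$-equivalence. Every $Y_n$-equivalence is realized by a disjoint union of trees with $n$ nodes.

\item[(C2)] Suppose that one leaf of a tree $T$ with $n$ nodes, the \emph{root}, bounds a disc that induces its framing and otherwise misses $T$. Then $M^T=M$. If the disc meets a link $L$ in one point, the surgery band-sums that component with the boundary of a grope of class $n+1$ embedded in $M\setminus L$. This boundary is an iterated commutator of the other leaves. The new link $L'$ has the same linking matrix, and $M_{L'}=(M_L)^T$.

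Conversely, a band sum with the boundary of such a grope is realized by surgeries of this kind. For a punctured torus, one Y-graph suffices. Its other two leaves are a symplectic basis of the torus, framed by the torus.

\item[(C3)] Choose a node of a tree, with branches containing $p$, $q$ and $r$ leaves. Surgery on the tree equals surgery on a Y-graph at that node, inside $H$. A branch with one leaf keeps its leaf. Any other branch is replaced by a null-homologous leaf of framing $0$, which is an iterated commutator of the leaves of the branch.

\item[(C4)] Changing a crossing between a leaf of a tree with $i$ nodes and a leaf of another tree with $j$ nodes changes the result of surgery by a $Y_{i+j}$-equivalence.

\item[(C5)] For a Y-graph, $H'$ is a handlebody and $H'\cup-H$ is the standard genus $3$ splitting of $T^3$. The leaves are the coordinate circles, with their product framings.
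\end{itemize}

Call a framed knot in a spin 3-manifold \emph{even} if the spin structure extends over a 2-handle attached along it. A null-homologous knot of framing $0$ is even for every spin structure.

In dimension four we need only the first, smooth, part of the proof of the disc embedding theorem. It has no hypothesis on the fundamental group. Below, $\lambda$ and $\mu$ are the intersection and self-intersection numbers over the group ring.

\begin{proposition}[Freedman--Quinn; {\cite[\S\S2.7, 5.1]{FQ}, \cite[Chapters 16, 17]{DET}}]\label{prop.FQ}
Let $f_1,\dots,f_d$ be properly immersed discs in a 4-manifold, with disjoint embedded boundaries. Let $g_1,\dots,g_d$ be immersed spheres with trivial normal bundles, such that
$$\lambda(f_i,g_j)=\delta_{ij},\qquad\lambda(g_i,g_j)=0,\qquad\mu(g_i)=0 .$$
Then, for every $h$, the framed circles $\partial f_i$ bound disjoint embedded framed gropes of height $h$, hence of class $2^h$. The bottom surface of the $i$-th grope has intersection number $\delta_{ij}$ with $g_j$.
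\end{proposition}

Here \emph{framed} means that a neighborhood of the grope is $V\times[-1,1]$, where the handlebody $V$ is the standard 3-dimensional thickening of the grope. The last assertion holds because the construction changes the homology class of $f_i$ only by adding copies of the $g_j$.

\subsection{Comparisons}

A comparison of level $k$ gives $M'$ a spin structure and identifies its nilpotent quotient with $N$. So comparisons can be inverted and composed.

\begin{lemma}\label{lem.add}
The invariants $\delta$ and $\rho$ are additive under composition. A homology cobordism gives comparisons of every level with $\delta=0$ and $\rho=0$.
\end{lemma}

\begin{proof}
Attaching $M'\times[0,1]$ to $(M''\cup-M')\sqcup(M'\cup-M)$ gives a spin bordism over $N$ to $M''\cup-M$. By Wall's formula \cite{W1}, its signature is the Maslov index of three Lagrangians in $H_1(\partial M;\mathbb Q)$. All three equal the kernel of the map to $H_1(N;\mathbb Q)$, so the signature is zero.

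Over a homology cobordism the spin structure extends, and the signature is zero. Both ends induce isomorphisms on lower central quotients, by Stallings' theorem \cite{St}.
\end{proof}

\begin{lemma}\label{lem.torus}
Let the leaves of a Y-graph $Y\subset M$ represent $u\in G_p$, $v\in G_q$ and $w\in G_r$, where any two of $p,q,r$ add up to at least $k$. Suppose that some leaf is even. Then there is a comparison of level $k$ from $(M,s)$ to $M^Y$ with $\rho=0$ and $\delta=\pm t(u,v,w)$. A factor of the torus bounds exactly when the corresponding leaf is even.
\end{lemma}

\begin{proof}
Glue $T^3\times[0,1]$ to $M\times[0,1]$ along $H$, using (C5). This gives a cobordism $W$ from $M\sqcup T^3$ to $M^Y$. The spin structure on $H$ extends uniquely to $T^3$, so $s$ extends to $W$. The group $\pi_1W$ is the quotient of $G$ by the commutators of $u,v,w$. These lie in $G_k$, so $\pi_1W/(\pi_1W)_k=N$ and $f$ extends to $W$.

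Let $\Pi=\pi_1(M^Y)$. We can also build $W$ by gluing $T^3\times[0,1]$ to $M^Y\times[0,1]$ along $H'$. Thus $\pi_1W=\Pi/K$, where $K$ is normally generated by the commutators of three elements $u',v',w'$ that map to $u,v,w$. We have $u'\in\Pi_pK$, $v'\in\Pi_qK$ and $w'\in\Pi_rK$. Hence $K\subseteq\Pi_k[\Pi,K]$, and iterating gives $K\subseteq\Pi_k$. So we have a comparison of level $k$, and $W$ shows that $\delta=\pm t(u,v,w)$.

The signature of $W$ is zero by Wall's formula and (C1). The torus bounds $D^2\times T^2$ as a spin manifold. Hence $\rho=0$.
\end{proof}

\subsection{Hyperbolic links}

\begin{lemma}\label{lem.meridian}
Let $L$ be hyperbolic of depth $k\ge2$, and let $\Pi=\pi_1(M_L)$. Every meridian of $L$ lies in $\Pi_k$. With its disc framing from $M$, it is even for every spin structure on $M_L$.
\end{lemma}

\begin{proof}
Let $E=\pi_1(M\setminus L)$, and let $K$ be the normal closure of the meridians $m_j$. The $i$-th longitude lies in $E_kK$. So it is congruent to a product $\prod_jm_j^{c_{ij}}$ modulo $E_k[E,K]$. Intersecting with Seifert surfaces shows that $(c_{ij})$ is the linking matrix $J$. The longitudes die in $\Pi$, and $J$ is unimodular. Hence the image $\bar K$ of $K$ satisfies $\bar K\subseteq\Pi_k[\Pi,\bar K]$, and so $\bar K\subseteq\Pi_k$.

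The meridians are therefore null-homologous in $M_L$. Their framings are the diagonal entries of $-J^{-1}$, which vanish.
\end{proof}

\begin{lemma}\label{lem.homotopy}
Let $L$ and $L'$ be componentwise homotopic hyperbolic links. Then $L'$ is obtained from $L$ by a sequence of surgeries on Y-graphs. Each of these has two leaves that are meridians of the current link, with their disc framings.
\end{lemma}

\begin{proof}
We pass from $L$ to $L'$ by crossing changes along disjoint arcs. A crossing change between $L_i$ and $L_j$ is a band sum of $L_i$ with a meridian of $L_j$. For $i\ne j$ the linking number is preserved, so the changes can be grouped in pairs of opposite sign. We pair each change with $i=j$ with a trivial change of the opposite sign, made in a small kink next to the foot of its band.

Perform one pair at a time. Slide the feet of the two bands together along $L_i$. Join the two meridians by a thin tube along an arc of $L_j$ that avoids the feet. The tube and the bands form a punctured torus in the complement of the link, and the pair of changes is a band sum with its boundary. One curve of a symplectic basis is a meridian of $L_j$. Now apply (C2).
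\end{proof}

The next lemma is a spin version of an argument of Cochran, Gerges and Orr \cite{CGO}.

\begin{lemma}\label{lem.link}
In Theorem~\ref{thm.even}, (ii) implies (iii).
\end{lemma}

\begin{proof}
Choose a connected spin cobordism $X$ over $N$ from $M$ to $M'$. As $\rho=0$, we can make its signature zero by adding $K3$ surfaces. Surgery on circles makes $\pi_1X=N$.

Take a handle decomposition on $M$ without 0- or 4-handles. The map $G\to\pi_1X$ is onto, so the core of each 1-handle can be closed up in $M$ to a circle that is null-homotopic in $X$. Surgery on this circle, framed so as to keep $X$ spin, replaces the 1-handle by a 2-handle. It changes neither $\pi_1X$ nor the signature. We treat the 3-handles in the same way from $M'$.

Now $X$ is the trace of surgery on a link $L$. The components die in $N$, so they lie in $G_k$. The linking matrix is even and has signature zero. It is unimodular because $H_1(M')\to H_1(X)$ is an isomorphism. Such a matrix is congruent to $J$. The congruence is realized by handle slides and changes of orientation, which keep the components in $G_k$.
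\end{proof}

\section{Proofs}\label{sec.proofs}

\subsection{The effect of surgery on a tree}

\begin{proposition}\label{prop.nec}
If $M\approx_{2k-2}M'$ with $k\ge2$, there is a comparison of level $k$ with $\delta=0$ and $\rho=0$. If $M\approx_{2k-3}M'$ with $k\ge3$, there is one with $\delta\in\cS_k(N)$ and $\rho=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.add} it suffices to treat surgery on a single tree. A tree with $\ell$ leaves has a node at which each branch contains at most $\ell/2$ leaves. Here $\ell=2k$ or $\ell=2k-1$, so any two branches together contain at least $k$ leaves. Also $\ell\ge4$, so some branch contains at least two.

Replace the tree by a Y-graph at this node, using (C3). The leaves of weight at least $2$ are even. Lemma~\ref{lem.torus} gives $\rho=0$ and $\delta=\pm t(u,v,w)$. If $\ell=2k-1$, this class lies in $\cS_k(N)$ by definition. If $\ell=2k$, it is the image of the class in Lemma~\ref{lem.vanish}, with $F=\pi_1H$, and so it is zero.
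\end{proof}

\begin{proposition}\label{prop.real}
Let $k\ge3$. Suppose there is a comparison of level $k$ from $(M,s)$ to $M'$ with $\delta\in\cS_k(N)$ and $\rho=0$. Then $M$ is $Y_{2k-3}$-equivalent to a spin manifold $M''$ that has a comparison of level $k$ to $M'$ with $\delta=0$ and $\rho=0$.
\end{proposition}

\begin{proof}
The class $t(u,v,w)$ is additive in each variable of weight at least $2$. The bordism is the product of $T^2$ with a pair of pants whose three boundary circles bound. So $\cS_k(N)$ is generated by the classes in which $u$, $v$ and $w$ are iterated commutators of lengths $p$, $q$ and $r$.

For such a class, choose a tree with $2k-1$ leaves whose three branches at one node spell $u$, $v$ and $w$. If a weight is $1$, choose the framing of that leaf to give the required spin structure. By (C3) and Lemma~\ref{lem.torus}, surgery on this tree gives a comparison with $\rho=0$ and $\delta=\pm t(u,v,w)$. Exchanging two branches changes the sign. A sequence of such surgeries therefore realizes any element of $\cS_k(N)$, and Lemma~\ref{lem.add} finishes the proof.
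\end{proof}

\subsection{Surgery on deep links}

The aim of this section is the following theorem.

\begin{theorem}\label{thm.deep}
If $L\subset M$ is hyperbolic of depth $n+1$, then $M_L\approx_nM$.
\end{theorem}

We first give a criterion for $Y_n$-cobordism in terms of gropes. A \emph{closed framed grope} is a framed grope whose boundary is capped off by a disc with the same framing.

\begin{proposition}\label{prop.grope}
Let $X$ be the trace of surgery on a hyperbolic link $L$ with $2d$ components. Suppose that $X$ contains disjoint closed framed gropes $\Gamma_1,\dots,\Gamma_d$ of class at least $n+1$. Suppose also that there are classes $\beta_j\in H_2(X)$ with $\Gamma_i\cdot\beta_j=\delta_{ij}$. Then $M_L\approx_nM$.
\end{proposition}

\begin{proof}
A regular neighborhood $U_i$ of $\Gamma_i$ is $V_i\times[-1,1]$ with one 2-handle attached, where $V_i$ is a handlebody, of genus $c_i$ say. The attaching circle has framing $0$. It bounds an embedded grope of class at least $n+1$ in
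$$\partial(V_i\times[-1,1])=\#^{c_i}S^1\times S^2 .$$
By (C2), $\partial U_i$ is $Y_n$-equivalent to $\#^{c_i+1}S^1\times S^2$. Put $c=\sum c_i$.

Join each $U_i$ to a collar of $M$ by a thickened arc. Call the union $X_1$, and let $Z$ be the closure of its complement. Then $Z$ is a cobordism from $P=M\#\partial U_1\#\cdots\#\partial U_d$ to $M_L$. There is a union $T\subset P$ of trees with $n$ nodes, disjoint from the summand $M$, such that
$$P^T=M\,\#\,(\#^{c+d}S^1\times S^2).$$
We record two facts about $Z$. First, $X_1$ is built on $M$ from $c$ 1-handles and $d$ 2-handles. Hence
\begin{equation}\label{eq.chi}
\chi(Z,P)=2d-(d-c)=c+d .
\end{equation}
Second, let $\Gamma=\bigcup\Gamma_i$. By duality, $H_1(X,X\setminus\Gamma)=H^3(\Gamma)=0$ and $H_2(X,X\setminus\Gamma)=H^2(\Gamma)=\Z^d$. The classes $\beta_j$ generate the latter group. So $H_1(Z)\to H_1(X)$ is an isomorphism. It follows that $H_1(M_L)$, and $H_1$ of the summand $M$ of $P$, both map isomorphically to $H_1(Z)$.

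Build $Z$ on $M_L$ from handles of index $1$, $2$ and $3$. Since $H_1(Z,M_L)=0$, we can slide the 2-handles so that some of them cancel the 1-handles algebraically. Those 2-handles and the 1-handles form a homology cobordism between $M_L$ and a manifold $M_1$. The rest of $Z$ is a cobordism $Z_1$ from $P$ to $M_1$. Seen from $P$, it has only 1- and 2-handles. The inclusion $Z_1\subset Z$ is a homology equivalence.

By general position, the handles of $Z_1$ are attached away from $T$. So $T$ also lies in $M_1$, and attaching the same handles to $P^T$ gives a cobordism $Z_1^T$ from $P^T$ to $M_1^T$. By (C1) we have $H_1(Z_1^T)\cong H_1(Z_1)$, compatibly with the maps from the summand $M$.

Finally, attach $c+d$ 1-handles to $M\times[0,1]$ to reach $P^T$, and then attach $Z_1^T$. This is a cobordism $W$ from $M$ to $M_1^T$ with only 1- and 2-handles. The map $H_1(M)\to H_1(W)$ is onto, and $\chi(W,M)=0$ by \eqref{eq.chi}. Thus $H_2(W,M)$ is free of rank zero, and $W$ is a homology cobordism. We conclude that $M\approx_nM_1^T\approx_nM_1\approx_nM_L$.
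\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.deep}]
We change $L$ three times. Each change keeps $L$ hyperbolic and preserves the $Y_n$-cobordism class of $M_L$.

\step{1}{Making $L$ null-homotopic.}

Each component is homotopic to a product of iterated commutators of length $n+1$. By (C2) we can cancel these one at a time, using trees with $n$ nodes. So we may assume that $L$ is null-homotopic.

The trace $X$ of $L$ now has fundamental group $G$. The core of the $i$-th handle and a null-homotopy of $L_i$ form a sphere $e_i$. Its self-intersection number is zero, so we may immerse it with trivial normal bundle. Choose paths from the base point to these spheres. Let $\Psi$ be the upper triangular matrix over $\Z G$ with $\Psi_{ij}=\lambda(e_i,e_j)$ for $i<j$, and with $\Psi_{ii}$ a representative of $\mu(e_i)\in\Z G/\langle g-g^{-1}\rangle$. For row vectors $x,y$ we have \cite[\S5]{W3}
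$$\lambda(xe,ye)=x(\Psi+\Psi^*)y^*,\qquad\mu(xe)=x\Psi x^* .$$
These formulas are unchanged if we add $B-B^*$ to $\Psi$. As $L$ is hyperbolic, $\Psi\equiv\Psi_0\bmod I$.

\step{2}{Making the form standard modulo $I^n$.}

Take $C$ as in Lemma~\ref{lem.hensel}, and write $e_i'=\sum_jC_{ij}e_j$ as a sum of terms $\pm ge_j$. For each term take a parallel copy of the core of the $j$-th handle, oriented according to the sign. For each $i$, join these copies by bands in $M$ that represent the elements $g$. We obtain disjoint embedded discs in $X$, bounded by a null-homotopic link $L'\subset M$.

The discs frame $L'$. Together with a collar of $M$, their neighborhoods form a copy $X'\subset X$ of the trace of $L'$. Its spheres can be taken to be the $e_i'$. Since $C\equiv1\bmod I$, the link $L'$ is hyperbolic and $H_*(X,X')=0$. So the closure of $X\setminus X'$ is a homology cobordism from $M_{L'}$ to $M_L$.

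After replacing $L$ by $L'$, each $\lambda(e_i,e_j)-J_{ij}$ lies in $I^n$, and each $\mu(e_i)$ has a representative in $I^n$.

\step{3}{Making the form exactly standard.}

The ideal $I^n$ is generated additively by the elements
$$z=\pm g(x_1-1)\cdots(x_n-1),\qquad g,x_1,\dots,x_n\in G .$$
It suffices to add such an element to one chosen $\lambda(e_i,e_j)$ with $i<j$, or to one $\mu(e_i)$ (the case $j=i$), while changing nothing else.

Let $m$ be a meridian of $L_j$, based along the path to $e_j$. Embed in $M\setminus L$ a grope of class $n+1$, with one punctured torus in each stage, whose boundary is
$$\omega=g\,[x_1,[x_2,\dots,[x_n,m]\dots]]^{\pm1}g^{-1}.$$
We choose it so that the meridian disc of $L_j$ is a framed cap for the curve $m$. Band-sum $L_i$ with $\omega$, using the path to $e_i$. By (C2) this changes $M_L$ by a $Y_n$-equivalence.

Compress the top stage of the grope along the cap, then the next stage along the resulting disc, and so on. This gives an embedded disc bounded by $\omega$, which meets $L$ only in $2^n$ points of $L_j$. Moving $L_i$ across this disc is a homotopy from the old link to the new one. Its only singularities are $2^n$ crossing changes between $L_i$ and $L_j$, with total sign zero.

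Inserting the track of this homotopy into the old spheres gives spheres for the new link. The sum of the signed group elements of the new double points is the Fox derivative $\partial\omega/\partial m$, evaluated at $m=1$. With a suitable choice of the exponent, this is $z$. No other intersection numbers change.

\step{4}{Conclusion.}

Now $\lambda(e_i,e_j)=J_{ij}$ and $\mu(e_i)=0$. Remove from $X$ a small ball that meets each of the spheres $e_1,e_3,\dots,e_{2d-1}$ in a trivial disc and misses the others. Apply Proposition~\ref{prop.FQ} to the punctured spheres, with duals $e_2,e_4,\dots,e_{2d}$ and with $2^h\ge n+1$. Putting the ball back closes up the gropes. Proposition~\ref{prop.grope} now gives $M_L\approx_nM$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.even}}

We have (i)$\Rightarrow$(ii) by Proposition~\ref{prop.nec}, and (ii)$\Rightarrow$(iii) by Lemma~\ref{lem.link}. For (iii)$\Rightarrow$(i) we increase the depth.

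\begin{proposition}\label{prop.lift}
Let $k\ge2$, and let $M'=M_L$ with $L$ hyperbolic of depth $k$. Then $M$ is $Y_{2k-2}$-equivalent to a manifold $M''$ from which $M'$ is obtained by surgery on a hyperbolic link of depth $k+1$.
\end{proposition}

\begin{proof}
We first replace $L$ by a model link in the same homotopy class.

\step{1}{A model for $L$.}

Let $O$ be a split union of $d$ Hopf links $a_i\cup b_i$ of framing $0$, inside a ball. Each component of $L$ is homotopic to a product of iterated commutators of length $k$. By (C2), there are disjoint trees with $k-1$ nodes, rooted at meridians of $O$, that turn $O$ into a hyperbolic link $L^0$ homotopic to $L$. We choose them to meet the ball only in their roots and in root edges that run straight out of it.

Surgery on $O$ gives back $M$. It turns the roots on $a_i$ into parallel copies of one component of a $0$-framed Hopf link. The roots on $b_i$ become parallel copies of the other component. Unlink these two families by crossing changes. By (C4), each change is a $Y_{2k-2}$-equivalence. At the end the roots bound disjoint discs that miss all the trees, so the surgery gives $M$ by (C2). Thus $M_0=M_{L^0}$ is $Y_{2k-2}$-equivalent to $M$.

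\step{2}{Comparing $L$ with its model.}

By Lemma~\ref{lem.homotopy} there is a sequence of links $L^0,L^1,\dots,L^j=L$, each obtained from the previous one by surgery on a Y-graph with two meridian leaves. All of them are hyperbolic of depth $k$. So $M_{L^{i+1}}$ is obtained from $M_{L^i}$ by surgery on a Y-graph. By Lemma~\ref{lem.meridian}, two of its leaves are even and lie in the $k$-th lower central subgroup of $\pi_1(M_{L^i})$.

Apply Lemma~\ref{lem.torus} at level $k+1$, with weights $(k,1,k)$. The resulting torus class lies in $\cS_{k+1}$. Composing, we get a comparison of level $k+1$ from $M_0$, with any spin structure, to $M'$, such that $\delta\in\cS_{k+1}$ and $\rho=0$.

By Proposition~\ref{prop.real}, $M_0$ is $Y_{2k-1}$-equivalent to a manifold $M''$ that has a comparison of level $k+1$ to $M'$ with $\delta=0$ and $\rho=0$. Lemma~\ref{lem.link} provides the link.
\end{proof}

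Assume (iii), and put $n=2k-2$. Apply Proposition~\ref{prop.lift} at depths $k,k+1,\dots,n$. Each application changes $M$ by a $Y_n$-equivalence. At the end, $M'$ is obtained by surgery on a hyperbolic link of depth $n+1$. Theorem~\ref{thm.deep} gives $M'\approx_nM$. \qed

\subsection{Proof of Theorem~\ref{thm.odd}}

The condition is necessary by Proposition~\ref{prop.nec}. If it holds, Proposition~\ref{prop.real} gives a manifold $M''$ that is $Y_{2k-3}$-equivalent to $M$. By Theorem~\ref{thm.even}, $M''\approx_{2k-2}M'$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor.fti}]
An invariant of degree less than $n$ is unchanged by $Y_n$-equivalence \cite{Go,Ha}. Now apply Theorem~\ref{thm.even}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.top}]
After connected sum with copies of $S^2\times S^2$, the cobordism becomes smooth \cite[\S8.6]{FQ}. It then has signature zero, and $s$ extends over it. By \cite{St}, both ends induce isomorphisms on all lower central quotients. So (ii) holds for every $k$.
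\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.stable}]
By Theorem~\ref{thm.even}, $M'=M_L$ for a hyperbolic link of depth $k$. Since $G_k=G_j$ for all $j\ge k$, this link has every depth, and Theorem~\ref{thm.deep} applies. If $H_1(M)$ is cyclic, then $G_2/G_3$ is a quotient of $\Lambda^2H_1(M)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.free}]
With any spin structure, $\#^mS^1\times S^2$ bounds the boundary sum of $m$ copies of $S^1\times B^3$. So its bordism classes and Rochlin invariants vanish, and the conditions are necessary by Theorem~\ref{thm.even}.

For the converse, fix $k$ and an isomorphism $G/G_{2k+1}\cong F/F_{2k+1}$. The maps
$$H_3(F/F_{2k+1})\to H_3(F/F_{k+1}),\qquad H_2(F/F_{k+1};\Z/2)\to H_2(F/F_k;\Z/2)$$
are zero. So $[M,s]\in\Om(F/F_k)$ comes from the 1-skeleton of $B(F/F_k)$, a wedge of $m$ circles. It is therefore a sum, over a set $A$ of generators $x$ of $F$, of the classes of $S^1_x\times T^2$, where $T^2$ has the non-bounding spin structure.

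Twist the spin structure on a bordism between $M$ and these tori by $\xi\in H^1(F/F_k;\Z/2)$. The signature is unaffected. The Rochlin invariant of $T^3$ is $8$ if no factor bounds, and $0$ otherwise. Hence
$$R(M,s+\xi)-R(M,s)=8\sum_{x\in A}\xi(x).$$
The left side vanishes for all $\xi$, so $A$ is empty and $[M,s]=0$. Theorem~\ref{thm.even} gives $M\approx_{2k-2}\#^mS^1\times S^2$.
\end{proof}

\section{Discussion}\label{sec.dis}

\subsection{Comparison with the results in low degree}

For closed manifolds and $k=2$, condition (ii) says that $M$ and $M'$ are spin bordant over $H_1$ and have equal Rochlin invariants. Massuyeau \cite{Ma1} characterized $Y_2$-equivalence by the homology, the linking pairing, the cohomology rings and the Rochlin function, using spin bordism over $H_1$. His theorem is the model for Theorem~\ref{thm.even}. In that degree homology cobordism is not needed. From degree $3$ on it is, since the Casson invariant is preserved by $Y_3$-equivalence.

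The fundamental class in $H_3(G/G_k)$ has been studied by Turaev \cite{Tu}, by Cochran, Gerges and Orr \cite{CGO} in connection with surgery on links of depth $k$, and by Cha and Orr \cite{CO} as an invariant of homology cobordism. Heap \cite{He} used spin bordism over $F/F_k$ to study the Johnson filtration. Theorem~\ref{thm.even} says that the spin refinement of this class, with the Rochlin invariant, is a complete invariant. It also identifies the exact term of the lower central series of the Torelli group to which the class corresponds.

\subsection{Comparison with the results for homology cylinders}

When $N=F/F_k$, the three layers of $\Om(N)$ have familiar counterparts. The group $H_3(N)$ carries the Johnson homomorphisms of degrees $k-1$ to $2k-3$ \cite{IO,He}. The group $H_2(N;\Z/2)=(F_k/F_{k+1})\otimes\Z/2$ matches the 2-torsion found in degree $2k-3$ in \cite{CST2}. The group $H_1(N;\Z/2)$ corresponds to the classical Arf invariants.

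Conant, Schneiderman and Teichner conjectured further 2-torsion invariants \cite{CST1,CST2}, whose first test case is the Bing double of a knot with nonzero Arf invariant. Theorems~\ref{thm.even} and~\ref{thm.odd} leave no room for invariants of $Y_n$-cobordism beyond $\delta$ and $\rho$. For example, a Bing double is a boundary link with unknotted components, so Corollary~\ref{cor.free} applies to its $0$-surgery.

\section{An epilogue}\label{sec.end}

Our results describe the part of the lower central series of the Torelli group that survives homology cobordism. The closed trivalent graphs of \cite{GL1} belong to the part that does not, and we have said nothing new about them. A classification up to $Y_n$-equivalence alone would have to combine the two. A first step is suggested by Step 2 of the proof of Theorem~\ref{thm.deep}. The matrix $C$ used there is invertible over the $I$-adic completion of $\Z G$, and so it has a class in $K_1$ of that ring.

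\begin{question}
Consider the equivalence relation generated by $Y_n$-equivalence and surgery on connected claspers with at least two loops. Is it classified by $\delta$, $\rho$, and a Reidemeister torsion over $\Z G/I^j$ for a suitable $j$?
\end{question}

\end{document}
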